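\documentclass[12pt]{amsart}
\usepackage{amssymb}
\renewcommand{\thesubsection}{\thesection(\roman{subsection})}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\Sn}{\mathfrak S_n}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\sH}{\mathsf H}
\newcommand{\Hilb}{X^{[n]}}
\newcommand{\hL}{\widehat L}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Hom}{Hom}
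\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ima}{Im}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\sgn}{\mathrm{sgn}}

\begin{document}
\title[Hall--Littlewood functions and Hilbert schemes]
{Hall--Littlewood Functions, Macdonald Polynomials and Hilbert Schemes of Points on Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hall--Littlewood functions, Macdonald polynomials, Hilbert scheme}
\subjclass{Primary 14C05, 05E05}
\maketitle

\section{Introduction}

The Macdonald polynomials $P_\lambda(q,t)$ are symmetric functions with two parameters. If we put $q=t^\alpha$ and let $t$ tend to $1$, they become the Jack polynomials $P^{(\alpha)}_\lambda$. For $q=0$ they are the Hall--Littlewood functions $P_\lambda(t)$, whose values at $t=1$ are the monomial symmetric functions $m_\lambda$.

Nakajima \cite{N} found the Jack polynomials in the Hilbert scheme $\Hilb$, where $X$ is the total space of the line bundle of degree $-\alpha$ on $C=\mathbb P^1$. The subschemes supported on $C$ form a subvariety $L$ of dimension $n$. Its components $L^\lambda$ are indexed by the partitions of $n$, and a general point of $L^\lambda$ has multiplicities $\lambda_1,\lambda_2,\dots$ at distinct points of $C$. His theorem identifies the intersection form with the Jack inner product, the class of $L^\lambda$ with $m_\lambda$, and the normalized class of a fixed point $Z_\lambda$ with $P_\lambda^{(\alpha)}$. He conjectured that equivariant K-theory gives a similar realization of the Macdonald polynomials.

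For the fixed points, this was achieved on the affine plane by Haiman \cite{H2,H3}. The Heisenberg action was carried over to K-theory in \cite{FT,SV}, and the homological theorem to the affine plane in \cite{LQW}. The varieties $L^\lambda$, which play the part of Schubert varieties, raise a different problem, because their classes in K-theory depend on their singularities. The closest earlier result known to us is Haiman's theorem \cite{H1} that the punctual Hilbert scheme, and hence $L^{(n)}$, is Cohen--Macaulay.

In this paper we treat every $\lambda$. Let $\cO^\lambda$ be the $S_2$-hull of the structure sheaf of $L^\lambda$, that is, the sheaf of functions which are regular outside a subset of codimension two. We prove the following. The first three statements hold for any nonsingular curve $C$ in any nonsingular quasi-projective surface $X$.
\begin{enumerate}
\item[(a)] The sheaf $\cO^\lambda$ is Cohen--Macaulay. Under the McKay correspondence it comes from an explicit sheaf on $C^n$, which for the affine line is the equivariant homology of the Springer fiber of type $\lambda$ (Theorem~\ref{thm:main}).
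\item[(b)] The variety $L^\lambda$ itself is Cohen--Macaulay if and only if $\lambda$ is a rectangle (Proposition~\ref{prop:hull}). So the hull in (a) cannot be avoided.
\item[(c)] The union of the $L^\lambda$ over any lower set, or any upper set, of the dominance order is Cohen--Macaulay (Theorem~\ref{thm:union}).
\item[(d)] On Nakajima's surface, the Euler form is the Macdonald inner product at $q=t^\alpha$, and the class of $\cO^\lambda$ is $P_\lambda(t)$ up to a power of $t$. The normalized fixed points are unitriangular in these classes and correspond to $P_\lambda(q,t)$ (Theorems~\ref{thm:form} and~\ref{thm:Mac}).
\end{enumerate}
Thus all three parts of Nakajima's theorem lift to K-theory, and his theorem is the limit $t\to1$. We use Haiman's theorems throughout and do not reprove them.

Let us describe the method. Let $\fJ$ be the ideal of the big diagonal in $(\C^2)^n$. By duality, (a) reduces to showing that the quotient of $\fJ^j$ by the $n$ coordinates normal to $C$ is built from cohomology rings of Springer fibers. We realize $\fJ^j$ as the homology of a space of pairs consisting of a lattice and a matrix. The quotient turns out to be the homology of the open subset where the lattice generates everything under the matrix. On the strata of this open subset, scaling the matrix leads to cells on which its Jordan type is constant. Each cell contributes one Springer fiber.

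The realization of $\fJ^j$ in homology is due to Kivinen \cite{Ki}, building on \cite{GKM}, and a version with varying matrix appears in \cite{GKO}. The idea of passing to an open subset, stratified by Hessenberg varieties, occurs for a fixed matrix in the work of Carlsson and Oblomkov \cite{CO} and of Carlsson and Mellit \cite{CM}. The homological properties of Springer representations that we need are due to Kato \cite{Ka1,Ka2}. Hall--Littlewood functions also appear in Carlsson's formula \cite{Ca} for Euler characteristics of tautological bundles.

\section{Preliminaries}

\subsection{Symmetric Functions}
We follow \cite{M}. Let $\Lambda^n$ be the group of integral symmetric functions of degree $n$. For a partition $\lambda=(1^{m_1}2^{m_2}\cdots)$ of $n$, let $l(\lambda)$ be its length and $n(\lambda)=\sum(i-1)\lambda_i$. The dominance order is written $\le$. The Macdonald inner product is
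\[
\langle p_\lambda,p_\mu\rangle_{q,t}=\delta_{\lambda\mu}z_\lambda\prod_{i=1}^{l(\lambda)}\frac{1-q^{\lambda_i}}{1-t^{\lambda_i}} .
\]
The $P_\lambda(q,t)$ are orthogonal, and unitriangular in the $m_\mu$ with $\mu\le\lambda$. Their integral forms are
\[
J_\lambda(q,t)=c_\lambda(q,t)P_\lambda(q,t),\qquad c_\lambda(q,t)=\prod_{s\in\lambda}(1-q^{a(s)}t^{l(s)+1}).
\]
Let $\kappa$ be the substitution $p_r\mapsto(1-t^r)p_r$. We write $\Frob$ for the graded Frobenius characteristic, and $V_\lambda$ for the irreducible $\Sn$-module with characteristic $s_\lambda$.

Let $\C[\bx]=\C[x_1,\dots,x_n]$ and $A=\C[\bx]\rtimes\Sn$. The degree in $\bx$ is recorded by $t$. For a finitely generated graded $A$-module $M$ we put
\[
\ch M=\sum_i(-1)^i\Frob\Tor_i^{\C[\bx]}(M,\C)=\kappa(\Frob M)\in\Lambda^n[t^{\pm1}].
\]
Such a module has a finite resolution by finite sums of shifts of the projective modules $\C[\bx]\otimes V_\lambda$, and $\ch(\C[\bx]\otimes V_\lambda)=s_\lambda$.

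\subsection{Springer Representations}
Homology means Borel--Moore homology with complex coefficients. Let $V=\C^n$, $G=GL(V)$ and $\fg=\operatorname{End}V$. Let $B$ and $D$ be the groups of upper triangular and of diagonal matrices. Let $\wt\fg$ be the variety of pairs $(\theta,F)$, where $\theta\in\fg$ and $F$ is a $\theta$-stable complete flag. The direct image $\cS$ on $\fg$ of its constant sheaf carries an action of $A$ in the equivariant derived category \cite{Lu}. The $x_i$ act as the Chern classes of $F_i/F_{i-1}$, and $\Sn$ acts on $H_G^*(\wt\fg)=\C[\bx]$ in the usual way.

For a $G$-variety $Y$ with an equivariant map $\theta\colon Y\to\fg$, put
\[
\wt Y=Y\times_\fg\wt\fg,\qquad \sH(Y)=H^G_*(\wt Y).
\]
Up to regrading, $\sH(Y)=H_G^*(Y,\theta^!\cS)$. So it is an $A$-module. The exact sequence of a closed subvariety of $Y$ is $A$-linear, and so is pull-back along a fibration in affine spaces over $Y$. If $\theta$ is smooth, then $\sH(Y)$ is isomorphic to the $A$-module $H_G^*(\wt Y)=H_G^*(Y,\theta^*\cS)$. We also have $\sH(Y)=H^D_*(Y^+)$ up to a shift, where $Y^+$ is the locus on which $\theta$ is upper triangular.

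Let $\mathcal B_\lambda$ be the fiber of $\wt\fg$ over a nilpotent matrix of Jordan type $\lambda$. The $A$-module $R_\lambda=H^*(\mathcal B_\lambda)$ is a quotient of $\C[\bx]$, and
\[
\Frob R_\lambda=\sum_\mu t^{n(\lambda)}K_{\mu\lambda}(t^{-1})s_\mu ,
\]
where $K_{\mu\lambda}$ is the Kostka--Foulkes polynomial \cite{DP,GP}.

For a nonsingular curve $C$, let $S^\lambda C=\prod_kS^{m_k}C$. We write its points as $(a_1,\dots,a_{l(\lambda)})$, up to permutations preserving $\lambda$. Put
\[
s\colon S^\lambda C\to S^nC,\quad s(a)=\sum\lambda_i[a_i],\qquad
\Gamma_\lambda=(C^n\times_{S^nC}S^\lambda C)_{\mathrm{red}} .
\]
Define an $\Sn$-equivariant sheaf on $\Gamma_\lambda$ by
\[
\Delta_\lambda=\mathcal Hom_{\cO_{S^\lambda C}}(\cO_{\Gamma_\lambda},\cO_{S^\lambda C}).
\]
We regard it as a sheaf on $C^n$ by finite direct image. Since $\cO_{\Gamma_\lambda}^{\Sn}=\cO_{S^\lambda C}$, its invariant part is freely generated over $\cO_{S^\lambda C}$ by the averaging map $\tau$.

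For $C=\C$ this is a graded $A$-module, with the following known description (cf.\ \cite{GM}). The reductive part of the centralizer of the nilpotent matrix is $G_\lambda=\prod GL_{m_k}$. The ring $H^*_{G_\lambda}(\mathcal B_\lambda)$ is free over $H^*_{G_\lambda}(pt)=\C[S^\lambda C]$ with fiber $R_\lambda$, so it is generated over this ring by $\bx$. It embeds in the equivariant cohomology of the finitely many fixed points of a maximal torus. At these points $\bx$ runs through the rearrangements of the list in which $a_i$ occurs $\lambda_i$ times. Hence the ring is $\C[\Gamma_\lambda]$, and
\[
\Delta_\lambda=H_*^{G_\lambda}(\mathcal B_\lambda).
\]
The Hilbert series of $\C[S^\lambda C]$ is $1/b_\lambda(t)$, where $b_\lambda(t)=\prod_k\prod_{i=1}^{m_k}(1-t^i)$. Also $\kappa(\sum_\mu K_{\mu\lambda}(t)s_\mu)=b_\lambda(t)P_\lambda(t)$ by \cite[Chapter~III]{M}. Therefore
\begin{equation}\label{eq:chDelta}
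\ch\Delta_\lambda=t^{-n(\lambda)}P_\lambda(t).
\end{equation}

\begin{Theorem}[Kato \cite{Ka1}; see also \cite{Ka2}]\label{thm:Kato}
For all partitions $\lambda,\mu$ of $n$ and all $i>0$, we have $\Ext_A^i(\Delta_\lambda,R_\mu)=0$.
\end{Theorem}

In Kato's notation the two modules are $\wt K_\lambda$ and $K_\mu^*$.

Call a graded $A$-module $N$ \emph{good} if $\Ext^i_A(\Delta_\lambda,N)=0$ for all $\lambda$ and all $i>0$. Shifts, direct sums and extensions of good modules are good. Moreover, $N$ is good if it has good quotients $N/N'$ with $N'$ beginning in arbitrarily high degree. Indeed, by the finite projective resolution of $\Delta_\lambda$, a given graded piece of the Ext group involves only finitely many degrees of $N$.

\subsection{The McKay Correspondence}
Let $X$ be a nonsingular quasi-projective surface, and let $X_n$ be the reduced fiber product of $\Hilb$ and $X^n$ over $S^nX$. Let $\pi_1,\pi_2$ be the projections of $X_n$, and $\cP=\pi_{1*}\cO_{X_n}$. For an $\Sn$-equivariant complex $M$ on $X^n$ put
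\[
\Psi(M)=(\pi_{1*}L\pi_2^*M)^{\Sn}.
\]
For $X=\C^2$, with coordinates $(x,y)$, this is $(\cP\otimes^L_{\C[\bx,\by]}M)^{\Sn}$. In this case let $\cO(1)$ be the determinant of the tautological bundle, which is ample, and let $\fJ\subset\C[\bx,\by]$ be the ideal generated by the alternating polynomials. Let $T=(\C^*)^2$ act so that the functions $x$ and $y$ have characters $t$ and $q^{-1}$. Let $Z_\lambda$ be the fixed point with ideal $(y^{\lambda_1},xy^{\lambda_2},\dots,x^{l(\lambda)})$.

\begin{Theorem}[Haiman \cite{H2,H3}, Bridgeland--King--Reid \cite{BKR}]\label{thm:Haiman}
The sheaf $\cP$ is a vector bundle, and $\Psi$ is an equivalence of bounded derived categories. For $X=\C^2$ its inverse is $\RHom(\cP,-)$, and the following hold.
\begin{enumerate}
\item $\cP^\vee\cong\cP(-1)\otimes\sgn$, compatibly with the action of $\C[\bx,\by]\rtimes\Sn$.
\item $R\Gamma(\cP(j))=\fJ^j\otimes\sgn^j$ for large $j$.
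\item $\fJ^j=\bigcap_{i<k}(x_i-x_k,y_i-y_k)^j$. It is free over $\C[\bx]$ and over $\C[\by]$.
\item The fiber of $\cP^\vee$ at $Z_\lambda$ satisfies $\kappa(\Frob\cP^\vee|_{Z_\lambda})=t^{-n(\lambda)}J_\lambda(q,t)$.
\end{enumerate}
\end{Theorem}

See \cite{Kr} for the equivalence in this direction.

\section{Homology Group of a Space of Lattices}

Fix $j\ge0$, and consider the $A$-module
\[
N_j=(\fJ^j/\by\fJ^j)\otimes\sgn^j .
\]
This section is devoted to the following result.

\begin{Theorem}\label{thm:good}
The module $N_j$ is good.
\end{Theorem}

Let $E_0=\C[[\varpi]]^n$, with basis $e_1,\dots,e_n$, so that $V=E_0/\varpi E_0$. Let $\Gr_d$ be the projective variety of submodules $E\subset E_0$ of colength $d$. Choose $m>d$, let $\fg_m=\fg\otimes\C[\varpi]/\varpi^m$, and put
\[
M_d=\{(E,\gamma)\in\Gr_d\times\fg_m\mid\varpi^j\gamma E\subset E\},\qquad\theta=\gamma\bmod\varpi .
\]
Increasing $m$ only multiplies $M_d$ by a vector space. Let $\mathfrak i\subset\fg_m$ be the subspace on which $\theta$ is upper triangular, so that $M_d^+\subset\Gr_d\times\mathfrak i$. The orbits of the Iwahori subgroup pave $\Gr_d$ by affine spaces, and $M_d^+$ is a vector bundle over each of them. Hence $\sH(M_d)$ is a free $\C[\bx]$-module of finite rank.

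The $D$-fixed points of $\Gr_d$ are the lattices spanned by $\varpi^{c_1}e_1,\dots,\varpi^{c_n}e_n$. We write $\by^c$ for the class of such a point. Localization gives a map
\[
\iota_d\colon\sH(M_d)\to H_*^D(\Gr_d\times\mathfrak i)\cong H_*^D(\Gr_d)\subset\C(\bx)[\by].
\]
The Springer action on $\sH(\Gr_d\times\fg_m)=H^G_*(\Gr_d)\otimes_{\C[\bx]^{\Sn}}\C[\bx]$ is on the second factor. So $\iota_d$ is $A$-linear when $\Sn$ permutes $\bx$ and $\by$ simultaneously. It is injective, because $M_d^+$ and $\Gr_d\times\mathfrak i$ have the same $D$-fixed locus.

Define $\rho e_1=\varpi e_n$ and $\rho e_i=e_{i-1}$ for $i>1$. For $0\le k\le n$ let
\[
M^+_{d,k}=\{(E,\gamma)\in M_d^+\mid E\subset\rho^kE_0\}.
\]
The condition says that the image of $E$ in $V$ lies in the span of $e_1,\dots,e_{n-k}$. The element $\rho$ normalizes $D$ and the Iwahori subalgebra $\mathfrak I$. Taking $\gamma$ modulo $\varpi^m\mathfrak I$ multiplies all our varieties by one and the same vector space. After this change, $\rho^k$ gives an isomorphism
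\begin{equation}\label{eq:rot}
M^+_{d-k}\cong M^+_{d,k}.
\end{equation}
On $\C(\bx)[\by]$ the element $\rho$ acts by a cyclic permutation followed by multiplication by $y_n$. Hence
\begin{equation}\label{eq:yn}
\text{the image of $H_*^D(M^+_{d,1})$ under $\iota_d$ is }y_n\Ima\iota_{d-1}.
\end{equation}
In particular, $\bigoplus_d\Ima\iota_d$ is a $\C[\bx,\by]$-module.

The next lemma is a variant of results of \cite{Ki,GKO}. Let $\delta=\prod_{i<k}(x_i-x_k)$, and note that $\delta^{-j}\fJ^j\cong\fJ^j\otimes\sgn^j$.

\begin{Lemma}\label{lem:ideal}
The image of $\iota_d$ is the part of $\delta^{-j}\fJ^j$ of degree $d$ in $\by$.
\end{Lemma}

\begin{proof}
First let $n=2$ and $\eta=(y_1-y_2)/(x_1-x_2)$. The $\C[\bx,\by]$-module $\delta^{-j}\fJ^j$ is generated by $1,\eta,\dots,\eta^j$. For $k\le j$ we have $M_k=\Gr_k\times\fg_m$. The variety of complete chains of lattices from $E_0$ down to colength $k$ is a tower of projective lines. By the localization formula, its fundamental class maps to $\pm\eta^k$. So the image contains $\delta^{-j}\fJ^j$.

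The part of $\delta^{-j}\fJ^j$ of degree $d$ in $\by$ has a $\C[\bx]$-basis with $\bx$-degrees $-\min(k,j)$, for $0\le k\le d$. On the other hand, $\Gr_d$ has one Iwahori orbit of each dimension $k=0,\dots,d$, and the fiber of $M_d^+$ over it has codimension $\max(0,k-j)$ in $\mathfrak i$. So $\Ima\iota_d$ has a basis with the same degrees, and equality follows.

For general $n$, both modules are free over $\C[\bx]$. It suffices to compare their localizations at each prime $\mathfrak p$ of height one. All nonzero $D$-weights on the cells and on $\mathfrak i$ are roots. If $\mathfrak p$ contains no root, both localizations therefore have the basis $\by^c$.

Otherwise we may assume $\mathfrak p=(x_1-x_2)$. By the localization theorem we may replace $M_d^+$, $\Gr_d$ and $\mathfrak i$ by their fixed loci under the kernel of this root. (The Euler class of the moving part of $\mathfrak i$ is a unit at $\mathfrak p$.) The fixed locus of $M_d^+$ is the disjoint union, over $c_3,\dots,c_n$, of the varieties for $n=2$ times a vector space. So the localized image is the part of degree $d$ of
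\[
(x_1-x_2)^{-j}(x_1-x_2,\,y_1-y_2)^j\,\C[\bx]_{\mathfrak p}[\by].
\]
This agrees with $(\delta^{-j}\fJ^j)_{\mathfrak p}$ by Theorem~\ref{thm:Haiman}(3).
\end{proof}

For $E\in\Gr_d$ let $V_i$ be the image of $\varpi^{-i}E\cap E_0$ in $V$. This is a partial flag $V_0\subset V_1\subset\cdots$. By taking $E$ diagonal, one sees that the matrices $\theta$ which occur over $E$ form the linear space
\begin{equation}\label{eq:hess}
\fh=\{\theta\mid\theta V_i\subset V_{i+j}\text{ for all }i\}\supset\Hom(V,V_0).
\end{equation}
Call $(E,\gamma)$, or $\theta\in\fh$, \emph{stable} if $\sum_i\theta^iV_0=V$. The stable pairs form an open subset $M_d^{st}\subset M_d$.

We call an equivariant homology group \emph{pure} if it vanishes in odd degrees and its part of degree $k$ has Hodge weight $-k$.

\begin{Lemma}\label{lem:stable}
The module $\sH(M_d^{st})$ is pure and good.
\end{Lemma}

\begin{proof}
Stratify $\Gr_d$ by the orbits of $GL(E_0)$. Each orbit is fibered in affine spaces over a partial flag variety by $E\mapsto V_\bullet$. By \eqref{eq:hess}, the corresponding stratum of $M_d^{st}$ is fibered in affine spaces over
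\[
Y=\{(V_\bullet,\theta)\mid\theta V_i\subset V_{i+j},\ \theta\text{ stable}\},
\]
where the dimensions of the $V_i$ are fixed. It suffices to show that $\sH(Y)$ is pure and good, since the exact sequences of the stratification then break into short ones.

The variety $Y$ is nonsingular. The image of the differential of $\theta\colon Y\to\fg$ contains $[\fg,\theta]+\Hom(V,V_0)$. A matrix orthogonal to this space under the trace form commutes with $\theta$ and kills $V_0$, so it is zero by stability. Hence $\theta$ is smooth, $\wt Y$ is nonsingular, and $\sH(Y)\cong H_G^*(\wt Y)$.

Let $r=\dim V_0$. Add to the data an isomorphism $\C^r\cong V_0$, and divide by the free action of $G$. From $Y$ and $\wt Y$ we obtain nonsingular varieties $\cY$ and $\wt\cY$, with
\[
H_G^*(\wt Y)=H^*_{GL_r}(\wt\cY).
\]
Let $\cQ$ be the scheme of quotients $V$ of $\C[z]^r$ of length $n$, with $z$ acting as $\theta$. Then $\cY$ and $\wt\cY$ are projective over the open subset $\cQ^\circ\subset\cQ$ on which $\C^r\to V$ is injective.

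Let $c\in\C^*$ act by $\theta\mapsto c\theta$. The fixed points of $\cQ$ are the graded quotients. They form a projective scheme, in which those lying in $\cQ^\circ$ are a union of connected components. For a point of $\cQ^\circ$, the limit as $c\to0$ is the graded module associated with the filtration $\sum_{i\le k}\theta^iV_0$, and this lies in $\cQ^\circ$ again. Thus $\cY$ and $\wt\cY$ are semiprojective: their fixed loci are projective and all limits as $c\to0$ exist.

In a nonsingular semiprojective variety, the points which also have a limit as $c\to\infty$ form a projective subvariety, the core. Restriction to the core is an isomorphism in cohomology, and the cohomology is pure in the sense of Hodge theory \cite[\S1]{HR}. Let $\mathcal C$ be the core of $\cY$. The core of $\wt\cY$ is the inverse image of $\mathcal C$, so
\[
H^*(\wt\cY)=H^*(\mathcal C,\theta^*\cS).
\]

By the Bia\l ynicki-Birula decomposition, $\mathcal C$ is filtered by bundles of affine spaces over the fixed components. On $\mathcal C$ the matrix $\theta$ is nilpotent, and the limit in $\cQ$ as $c\to\infty$ is $\bigoplus\theta^iV/\theta^{i+1}V$. The dimensions of these summands determine the Jordan type and are constant on a fixed component. So the Jordan type is constant on each of the bundles.

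The diagonal torus of $GL_r$ has finitely many fixed points on each fixed component. Indeed, such a point has $V=\bigoplus_{i=1}^r\C[z]/z^{k_i}$, and the weights of $(\C^*)^r\times\C^*$ on this space are distinct. Hence the fixed components are paved by affine spaces. Altogether, $\mathcal C$ is paved by cells on each of which $\theta$ has a constant Jordan type.

On a cell of dimension $p$ and type $\mu$, the cohomology sheaves of $\theta^*\cS$ are constant. Its cohomology with compact support is therefore the $A$-module $R_\mu$, shifted by $2p$. It follows that $H^*(\wt\cY)$ is even and has a finite filtration by modules $R_\mu$. It is good by Theorem~\ref{thm:Kato}.

Finally, $H^*_{GL_r}(\wt\cY)$ is free over $H^*_{GL_r}(pt)$ with fiber $H^*(\wt\cY)$. So $\sH(Y)$ is pure, by Poincar\'e duality. Its quotients by the powers of the augmentation ideal of $H^*_{GL_r}(pt)$ are good, and hence it is good.
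\end{proof}

Let $[Y]$ denote the virtual Poincar\'e polynomial of a variety $Y$. It is additive, and multiplicative in Zariski locally trivial fibrations. We use the same $m$ for $M_0,\dots,M_d$, and put $M_d=\emptyset$ for $d<0$.

\begin{Lemma}\label{lem:count}
We have $[(M_d^{st})^+]=\sum_{k=0}^n(-1)^k\binom nk[M^+_{d-k}]$.
\end{Lemma}

\begin{proof}
We use \eqref{eq:rot}, multiply by $[G/B]$, and fiber over the orbits in $\Gr_d$. It remains to prove, for a fixed space $\fh$ as in \eqref{eq:hess}, that
\begin{equation}\label{eq:count}
\bigl[\{(\theta,F)\mid\theta\text{ stable}\}\bigr]=\sum_k(-1)^k\binom nk\bigl[\{(\theta,F)\mid V_0\subset F_{n-k}\}\bigr].
\end{equation}
Here $\theta\in\fh$, and $F$ is a complete flag preserved by $\theta$.

Put $U=\sum\theta^iV_0$ and $u=\dim U$. The position of $F$ is the $u$-element set
\[
\sigma=\{i\mid F_i\cap U\ne F_{i-1}\cap U\}.
\]
Let $Y_\sigma$ be the variety of pairs with position $\sigma$. We claim that $[Y_\sigma]$ depends only on $u$. Granting this, note that $V_0\subset F_{n-k}$ if and only if $\sigma\subset\{1,\dots,n-k\}$. Then \eqref{eq:count} follows from
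\[
\sum_k(-1)^k\binom nk\binom{n-k}u=\delta_{un}.
\]

To prove the claim, let $Q$ be the variety of triples $(\theta,F',F'')$, where $\dim U=u$ and $F',F''$ are complete flags in $U$ and $V/U$ preserved by $\theta$. Let $Z$ consist of such a triple, a map $\phi\in\Hom(V/U,V_0)$, and a flag $F$ of position $\sigma$ which induces $F',F''$ and is preserved by $\theta+\phi$. The matrix $\theta+\phi$ lies in $\fh$, has the same $U$ as $\theta$, and induces the same maps on $U$ and $V/U$. So the map $Z\to Y_\sigma$ given by $(\theta+\phi,F)$ is a vector bundle of rank $e=(n-u)\dim V_0$.

Locally on $Q$, split $V=U\oplus V/U$, and let $F^0$ be the split flag of position $\sigma$. Put $\mathfrak u=\Hom(V/U,U)$, and let $\mathfrak u_0\subset\mathfrak u$ consist of the maps preserving $F^0$. The flags of position $\sigma$ which induce $F',F''$ are the flags $(1+g)F^0$ with $g\in\mathfrak u/\mathfrak u_0$. Such a flag is preserved by $\theta+\phi$ exactly when
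\[
\theta_{12}+\phi+[\theta,g]=0\quad\text{in }\mathfrak u/\mathfrak u_0,
\]
where $\theta_{12}$ is the off-diagonal block of $\theta$. This equation is affine linear in $(\phi,g)$. Its linear part is surjective, because a map $U\to V/U$ which commutes with $\theta$ and kills $V_0$ is zero. So $Z\to Q$ is an affine bundle of rank $e$, and $[Y_\sigma]=[Q]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:good}]
The restriction $\sH(M_d)\to\sH(M_d^{st})$ is surjective. Indeed, the part of degree $k$ of the target has weight $-k$ by Lemma~\ref{lem:stable}. The homology of the closed complement in degree $k-1$ has weights at least $1-k$, so the boundary map vanishes.

The variety $M^+_{d,1}$ contains no stable pair. By \eqref{eq:yn} and $\Sn$-equivariance, the kernel of the restriction contains $\sum_iy_i\Ima\iota_{d-1}$. Let $N_{j,d}$ be the part of $N_j$ of degree $d$ in $\by$. By Lemma~\ref{lem:ideal} we get a surjection of graded $A$-modules
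\begin{equation}\label{eq:surj}
N_{j,d}\to\sH(M_d^{st}).
\end{equation}

Since $\fJ^j$ is free over $\C[\by]$, the Hilbert series of $N_{j,d}$ is $\sum_k(-1)^k\binom nk h_{d-k}$, where $h_d$ is the series of $\sH(M_d)$. The groups $\sH(M_{d-k})$ and $\sH(M_d^{st})$ are pure. So their series are $[M^+_{d-k}]$ and $[(M_d^{st})^+]$, multiplied by the series of $H_*^D(pt)$. By Lemma~\ref{lem:count}, the two sides of \eqref{eq:surj} have the same Hilbert series. Hence \eqref{eq:surj} is an isomorphism, and $N_j=\bigoplus_dN_{j,d}$ is good.
\end{proof}

\section{The Subvarieties and Their Singularities}

Let $C$ be a connected nonsingular closed curve in a nonsingular quasi-projective surface $X$. Let $L^\lambda\subset\Hilb$ be the closure of the set of subschemes with cycle $\sum\lambda_i[a_i]$, where the $a_i\in C$ are distinct. These varieties have dimension $n$, and they are the irreducible components of the locus $L$ of subschemes supported on $C$ \cite[\S4]{N}. All unions of components carry the reduced structure.

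Let $\hL^\lambda\subset\Hilb\times S^\lambda C$ be the closure of the set of pairs $(Z,a)$ such that the $a_i$ are distinct and $Z$ has cycle $s(a)$. The projection $\nu\colon\hL^\lambda\to L^\lambda$ is finite and birational. Put
\[
\cO^\lambda=\nu_*\cO_{\hL^\lambda}.
\]
Proposition~\ref{prop:hull} will show that this agrees with the definition in the introduction.

\begin{Theorem}\label{thm:main}
For every partition $\lambda$, the variety $\hL^\lambda$ is Cohen--Macaulay and flat over $S^\lambda C$. There is an isomorphism
\[
\Psi(\Delta_\lambda)\cong\cO^\lambda
\]
which sends $\tau$ to $1$.
\end{Theorem}

The isomorphism is determined by the last condition. So the theorem can be checked analytically locally over $S^nX$. Around the support of a cycle on $C$, choose disjoint bidiscs in which $C$ is an axis, and embed them disjointly in $\C^2$ along $\{y=0\}$. This reduces the theorem, and also Theorem~\ref{thm:union} below, to the case
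\[
X=\C^2,\qquad C=\{y=0\}.
\]
We work in this case unless we say otherwise, and regard $A$-modules as modules on which $\by$ acts by zero.

We need a stratification from \cite[\S4]{N}. The variety $L$ is the disjoint union of strata $W_\mu$, denoted there by $W^{\mu'}$, and
\[
L^\lambda=\overline{W_\lambda}\subset\bigcup_{\mu\le\lambda}W_\mu .
\]
On $W_\mu$ the length of $Z\cap C$ is $l(\mu)$. The limit under the scaling of $y$ makes $W_\mu$ a bundle of affine spaces over $S^\mu C$, compatibly with the maps to $S^nC$. Hence
\begin{equation}\label{eq:fiber}
\text{the fibers of $W_\mu\to S^nC$ have dimension at most $n-l(\mu)$.}
\end{equation}

The next lemma is essentially known; compare \cite{H2,GS}.

\begin{Lemma}\label{lem:cycle}
Let $M$ be a finitely generated graded $A$-module, and write $\ch M|_{t=1}=\sum k_\mu m_\mu$. Then the $n$-dimensional cycle of $\Psi(M)$ is $\sum k_\mu[L^\mu]$.
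\end{Lemma}

\begin{proof}
By additivity we may take $M=\C[\bx]\otimes V_\lambda$. Near a general point of $L^\mu$, the Hilbert scheme is a product of spaces of ideals $(f_i(y),x-g_i(y))$, with $f_i$ monic of degree $\mu_i$ and $\deg g_i<\mu_i$. Over this neighborhood, $X_n$ has one sheet for each coset of the Young subgroup $\mathfrak S_\mu$, obtained by ordering the roots of the $f_i$. On each sheet the equations $\by=0$ cut out transversally a copy of $L^\mu=\{f_i=y^{\mu_i}\}$. So $\cP/\by\cP$ is generically $\cO_{L^\mu}\otimes\C[\Sn/\mathfrak S_\mu]$. The multiplicity of $V_\lambda$ is the Kostka number, which is the coefficient of $m_\mu$ in $s_\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The variety $X_n$ is Cohen--Macaulay, and $\by=0$ has codimension $n$ in it. So $\by$ is a regular sequence on $\cP$. For a finitely generated $A$-module $M$, the derived dual of $\Psi(M)$ is $\RHom_{\C[\bx,\by]\rtimes\Sn}(M,\cP^\vee)$. The top term of the Koszul complex of $\by$ carries the sign character, which cancels the one in Theorem~\ref{thm:Haiman}(1). Therefore
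\begin{equation}\label{eq:dual}
\Psi(M)^\vee(1)\cong\RHom_A(M,\cP/\by\cP)[-n].
\end{equation}
For large $j$ this gives
\[
R\Gamma\bigl(\Psi(\Delta_\lambda)^\vee(j+1)\bigr)=\RHom_A(\Delta_\lambda,N_j)[-n].
\]
By Theorem~\ref{thm:good} the right side lies in degree $n$. Since $\cO(1)$ is ample, $\Psi(\Delta_\lambda)^\vee=\mathcal E[-n]$ for a sheaf $\mathcal E$.

The sheaf $\mathcal E$ is supported on $L$, which has codimension $n$. So $\Psi(\Delta_\lambda)=\mathcal E^\vee[n]$ lies in degrees $\ge0$. By its definition it also lies in degrees $\le0$. Hence it is a sheaf whose dual lies in degree $n$, that is, a Cohen--Macaulay sheaf of pure dimension $n$.

The algebra $\cP$ is a quotient of $\cO_{\Hilb}\otimes\C[\bx,\by]$. So our sheaf is a quotient of
\[
\cO_{\Hilb}\otimes\Delta_\lambda^{\Sn}=\cO_{\Hilb}\otimes\C[S^\lambda C]\,\tau .
\]
Thus it is the direct image of the structure sheaf of a closed subscheme $Y$ of $\Hilb\times_{S^nX}S^\lambda C$. This scheme is finite over $\Hilb$, so it is Cohen--Macaulay of pure dimension $n$. By \eqref{eq:chDelta} and Lemma~\ref{lem:cycle}, the image of its cycle is $[L^\lambda]$. Hence $Y$ is irreducible and generically reduced, and therefore reduced. A general cycle $\sum\lambda_i[a_i]$ has only one inverse image under $s$, so $Y=\hL^\lambda$.

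Finally, $\mu\le\lambda$ implies $l(\mu)\ge l(\lambda)$. By \eqref{eq:fiber}, the fibers of $\hL^\lambda\to S^\lambda C$ have dimension at most $n-l(\lambda)$. The source is Cohen--Macaulay and the target is nonsingular of dimension $l(\lambda)$, so the map is flat.
\end{proof}

\begin{Proposition}\label{prop:hull}
For any $X$ and $C$, the map $\nu$ is an isomorphism outside a closed subset of codimension at least two. So $\cO^\lambda$ is the $S_2$-hull of $\cO_{L^\lambda}$. The following conditions are equivalent:
\begin{enumerate}
\item $L^\lambda$ is Cohen--Macaulay;
\item $\nu$ is an isomorphism;
\item all nonzero parts of $\lambda$ are equal.
\end{enumerate}
\end{Proposition}

\begin{proof}
The first assertion is local over $S^nX$. Let $l=l(\lambda)$. Let $U_1\subset L^\lambda$ be the open set where the support has $l$ points. Let $U_2$ be the open set where it has at least $l-1$ points and $Z\cap C$ has length $l$. By \eqref{eq:fiber}, the locus with at most $l-2$ points has dimension at most $(l-2)+(n-l)$. The locus with $l-1$ points and length greater than $l$ has dimension at most $(l-1)+(n-l-1)$. So the complement of $U_1\cup U_2$ has codimension at least two.

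The map $s$ is injective and unramified where the $a_i$ are distinct. So $\nu$ is an isomorphism over $U_1$.

Since $U_2$ is reduced, $Z\mapsto Z\cap C$ is a morphism $U_2\to S^lC$. By density, its composite with $\nu$ is $\sum[a_i]$. It is therefore enough to check that the finite map
\[
a\longmapsto\Bigl(\sum\lambda_i[a_i],\ \sum[a_i]\Bigr)
\]
is injective and unramified where exactly one pair $a_i,a_k$ coincides. The parts of $\lambda$ at the other points can be read off from the image, and they determine the remaining two parts. This gives injectivity. If $\lambda_i\ne\lambda_k$, then $a_i$ and $a_k$ are recovered in a local coordinate from $\lambda_ia_i+\lambda_ka_k$ and $a_i+a_k$. If $\lambda_i=\lambda_k$, then $S^\lambda C$ records only $[a_i]+[a_k]$. So the map is unramified.

The first assertion and Theorem~\ref{thm:main} show that (1) and (2) are equivalent. If (3) holds, then $s$ is a closed embedding, which gives (2).

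Conversely, regard $S^nC$ as the variety of subschemes of $C$ in $\Hilb$. Then $a\mapsto(s(a),a)$ is a closed embedding of $S^\lambda C$ in $\hL^\lambda$. So (2) implies that $s$ is a closed embedding. Suppose that $\lambda$ has two different parts. Choose numbers $c_i$, not all zero and depending only on $\lambda_i$, with $\sum\lambda_ic_i=0$. In a local coordinate, the curve $a_i=c_i\epsilon$ has nonzero tangent vector in $S^\lambda C$ at $\epsilon=0$. But $\sum\lambda_ia_i^r$ vanishes to second order for every $r\ge1$. Hence $s$ is ramified, and (2) fails.
\end{proof}

For a set $I$ of partitions of $n$, put $L^I=\bigcup_{\lambda\in I}L^\lambda$.

\begin{Theorem}\label{thm:union}
For any $X$ and $C$, the variety $L$ is Gorenstein. If $I$ is an upper set or a lower set for the dominance order, then $L^I$ is Cohen--Macaulay.
\end{Theorem}

\begin{proof}
Let $\mathcal N\subset\fg$ be the nilpotent cone. The orbit of type $\lambda$ has codimension $2n(\lambda)$, and its module $\sH$ is $\Delta_\lambda$, which is even. The module $\sH(\mathcal N)$ is freely generated over $\C[\bx]$ by the fundamental class. This class is invariant, as one sees on the open orbit. If $I$ is an upper set, the orbits indexed by $I$ form an open subset of $\mathcal N$. We obtain an exact sequence of $A$-modules
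\begin{equation}\label{eq:filt}
0\to M'\to\C[\bx]\to M''\to0 .
\end{equation}
Here $M''$ is filtered by the modules $t^{2n(\lambda)}\Delta_\lambda$ with $\lambda\in I$, and $M'$ by those with $\lambda\notin I$, each occurring once.

By Theorem~\ref{thm:main}, $\Psi$ turns \eqref{eq:filt} into an exact sequence of Cohen--Macaulay sheaves of dimension $n$ with reduced cycles. The sheaf $\Psi(\C[\bx])=(\cP/\by\cP)^{\Sn}$ is a quotient of $\cO_{\Hilb}$. Hence $\Psi(\C[\bx])=\cO_L$ and $\Psi(M'')=\cO_{L^I}$.

The duality $\mathbb D=(-)^\vee(1)[n]$ is exact on Cohen--Macaulay sheaves of dimension $n$. By \eqref{eq:dual} it fixes $\cO_L$, so $L$ is Gorenstein. It also makes $\mathbb D\Psi(M')$ a Cohen--Macaulay quotient of $\cO_L$ with cycle $\sum_{\lambda\notin I}[L^\lambda]$. This quotient is the structure sheaf of the union over the lower set complementary to $I$.
\end{proof}

For example, the lower set $\{\lambda\mid\lambda_1\le k\}$ gives the reduced Hilbert scheme of $n$ points on the multiple curve $kC$. So this variety is Cohen--Macaulay for all $n$ and $k$.

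\section{Equivariant K-Theory and Fixed Points}

Now let $X$ be the total space of $\cO(-\alpha)$ over $C=\mathbb P^1$, with $\alpha>0$. It has two charts, with coordinates $(x,y)$ and $(x^{-1},x^\alpha y)$. The action of $T$ on the first chart extends to $X$. The subtorus $T_\alpha=\{q=t^\alpha\}$ fixes the fiber over $\infty$ pointwise. It is the complexification of the circle used in \cite{N}.

Let $K^T(L)$ be the Grothendieck group of equivariant coherent sheaves on $L$. The equivalence $\Psi$ is $T$-equivariant and preserves supports over $S^nX$. By d\'evissage it gives an isomorphism
\[
K^{T\times\Sn}(C^n)\cong K^T(L).
\]
We take the derived fiber at the point $(0,\dots,0)$ of $C^n$, and then the Frobenius characteristic. This defines
\[
\ch\colon K^T(L)\to\Lambda^n[q^{\pm1},t^{\pm1}].
\]
It can be computed on the first chart, where it agrees with the earlier $\ch$. The same construction for $T_\alpha$ amounts to putting $q=t^\alpha$.

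Since $L$ is projective, the Euler form
\[
\chi(\mathcal A,\mathcal A')=\sum_i(-1)^i\Ext^i_{\Hilb}(\mathcal A,\mathcal A')\in\Z[t^{\pm1}]
\]
is defined on $K^{T_\alpha}(L)$. Let a bar denote the substitution $t\mapsto t^{-1}$.

\begin{Theorem}\label{thm:form}
The map $\ch$ induces an isomorphism
\[
K^{T_\alpha}(L)/\operatorname{Rad}\chi\cong\Lambda^n[t^{\pm1}],
\]
and $\chi(\mathcal A,\mathcal A')=\langle\overline{\ch\mathcal A},\ch\mathcal A'\rangle_{t^\alpha,t}$.
\end{Theorem}

\begin{proof}
We may take $\mathcal A=\Psi(E)$ and $\mathcal A'=\Psi(E')$ for equivariant vector bundles $E,E'$ on $C^n$. Let $N$ be the normal bundle of $C^n$ in $X^n$. Then $\chi(\mathcal A,\mathcal A')$ is the $\Sn$-invariant part of
\[
\sum_i(-1)^i\chi\bigl(C^n,E^\vee\otimes E'\otimes\textstyle\bigwedge^iN\bigr).
\]
Apply the holomorphic Lefschetz formula to the product of a general element of $T_\alpha$ and a permutation of cycle type $\mu$. A fixed point places each cycle at $0$ or at $\infty$. A cycle of length $k$ at $0$ contributes the factor $(1-t^{\alpha k})/(1-t^k)$. A cycle at $\infty$ contributes zero, because $T_\alpha$ acts trivially on the normal line there. So only the origin contributes, and averaging over $\Sn$ gives the formula.

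The map $\ch$ is surjective, since $\Psi(\cO_{C^n}\otimes V_\lambda)$ goes to $s_\lambda$. The inner product is nondegenerate, so the kernel of $\ch$ is the radical.
\end{proof}

We extend scalars to rational functions and put
\[
G^\lambda=t^{n(\lambda)}[\cO^\lambda],\qquad
F_\lambda=\frac{t^{n(\lambda)}[\cO_{Z_\lambda}]}{c_\lambda(q,t)} .
\]

\begin{Theorem}\label{thm:Mac}
For every partition $\lambda$ we have
\[
\ch G^\lambda=P_\lambda(t),\qquad\ch F_\lambda=P_\lambda(q,t).
\]
The classes $G^\lambda$ form a $\Z[t^{\pm1}]$-basis of $K^{T_\alpha}(L)/\operatorname{Rad}\chi$. In this quotient the $F_\lambda$ are mutually orthogonal, and
\begin{equation}\label{eq:tri}
F_\lambda=G^\lambda+\sum_{\mu<\lambda}u_{\lambda\mu}(t)\,G^\mu
\end{equation}
for rational functions $u_{\lambda\mu}$. Moreover,
\[
\ch\cO_{L^I}=
\begin{cases}
\sum_{\lambda\in I}t^{n(\lambda)}P_\lambda(t)&\text{if $I$ is an upper set},\\[2pt]
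\sum_{\lambda\in I}t^{-n(\lambda)}P_\lambda(t^{-1})&\text{if $I$ is a lower set}.
\end{cases}
\]
\end{Theorem}

\begin{proof}
The isomorphism of Theorem~\ref{thm:main} is $T$-equivariant, since $\tau$ is invariant. So $\ch G^\lambda=P_\lambda(t)$ by \eqref{eq:chDelta}. We have $\Psi^{-1}(\cO_{Z_\lambda})=\cP^\vee|_{Z_\lambda}$, so the formula for $F_\lambda$ is Haiman's Theorem~\ref{thm:Haiman}(4).

The $P_\lambda(t)$ form a $\Z[t]$-basis of $\Lambda^n[t]$, and both families of polynomials are unitriangular in the $m_\mu$. With Theorem~\ref{thm:form}, this gives the basis and \eqref{eq:tri}. Distinct fixed points are orthogonal because their supports are disjoint.

The formula for an upper set follows from \eqref{eq:filt}. Twist $\mathbb D$ by a character so that it fixes $\cO_L$ equivariantly. By \eqref{eq:dual} it then fixes each $\Psi(\C[\bx]\otimes V_\lambda)$. Hence $\ch\mathbb D\Psi(M')=\overline{\ch M'}$, which is the formula for a lower set.
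\end{proof}

\begin{Remark}
The equality $\ch\cO_{L^\lambda}=t^{-n(\lambda)}P_\lambda(t)$ holds in $\Lambda^n[q^{\pm1},t^{\pm1}]$ exactly when $\lambda$ is a rectangle. Indeed, for any other $\lambda$, Proposition~\ref{prop:hull} shows that $\cO^\lambda/\cO_{L^\lambda}$ is a nonzero equivariant sheaf on the Hilbert scheme of the first chart. Its class is nonzero, because a large twist has sections and no higher cohomology. On that chart $\ch$ is injective.
\end{Remark}

Finally, let $t$ tend to $1$. By Lemma~\ref{lem:cycle}, $\ch$ becomes the cycle map followed by $[L^\mu]\mapsto m_\mu$. The Euler form becomes $(-1)^n$ times the intersection form, $G^\lambda$ becomes $[L^\lambda]$, and $P_\lambda(t^\alpha,t)$ becomes $P_\lambda^{(\alpha)}$. So \eqref{eq:tri} specializes to the expansion in the main theorem of \cite[\S6]{N}.

\end{document}
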